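\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\mf}{\mathfrak}

\begin{document}

\title[A Waldspurger formula for $\SO_{2n+1}\times\SO_2$]{A Waldspurger formula for $\SO_{2n+1}\times\SO_2$\\ via twisted descent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Waldspurger's formula from $\mathrm{PGL}_2=\SO_3$ to odd orthogonal groups of every rank. For a cuspidal representation of $\SO_{2n+1}$ with generic parameter and any character of an anisotropic $\SO_2$, we express the square of the Bessel period by a central $L$-value, with the constant conjectured by Y.~Liu. The number field is arbitrary and there are no local hypotheses. The proof compares two expansions of a Fourier coefficient of a residual Eisenstein series on $\SO_{4n+2}$. A local residue identity, deduced from the Plancherel formula, matches their local factors.
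\end{abstract}

\maketitle

\section{Introduction}

Waldspurger \cite{Wal85} computed the square of a toric period on $\GL_2$ and its inner forms in terms of a central $L$-value. Wen \cite{Wen} obtained the case of $\mathrm{PGL}_2$ and the trivial character anew, by evaluating the residue of a zeta integral in two ways. Since $\mathrm{PGL}_2=\SO_3$ and the torus is an $\SO_2$, this is the case $n=1$ of a conjecture of Liu \cite[Conjecture~2.5]{Liu} on Bessel periods for $\SO_{2n+1}\times\SO_2$. Furusawa and Morimoto proved that conjecture for the trivial character under local hypotheses \cite{FM21}, and for all characters when $n=2$ and the representation is tempered \cite{FM24}. We prove it for all $n$ and all characters.

Let $E/F$ be a quadratic extension of number fields with character $\eta$, and let $\psi$ be a nontrivial character of $F\backslash\A$. Let $V_0$ be a binary quadratic space with discriminant field $E$, and put
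\[
V=\mathbb H^{n-1}\perp Fe\perp V_0,\qquad G=\SO(V),\qquad T=\SO(V_0)\simeq E^\times/F^\times .
\]
Here $n\ge1$ and $\mathbb H$ is the hyperbolic plane; $G$ need not be split. The Bessel subgroup is $R=T\ltimes U$, where $U$ is the unipotent radical of the stabilizer of a maximal isotropic flag in $\mathbb H^{n-1}$. A character $\chi$ of $[T]=T(F)\backslash T(\A)$ and the generic character of $U$ attached to $\psi$ and $e$ define a character $\xi$ of $[R]$; see \S\ref{ss:coord}. With Tamagawa measures, put
\[
B(\phi)=\int_{[R]}\phi(r)\overline{\xi(r)}\,dr,\qquad
\langle\phi,\phi\rangle=\int_{[G]}|\phi(g)|^2\,dg .
\]

Let $\pi$ be an irreducible cuspidal representation of $G(\A)$ with generic parameter $\tau=\tau_1\boxplus\dots\boxplus\tau_r$. This means that the $\tau_i$ are distinct cuspidal representations of general linear groups, that each $L(s,\tau_i,\wedge^2)$ has a pole at $s=1$, and that $\pi$ transfers to $\tau$ at almost all places. Write $L(s,\tau\times\chi)=L(s,\tau_E\otimes\chi)$ and $\Delta_v=\prod_{j=1}^n\zeta_v(2j)$. The letter $\Lambda$ denotes an Euler product over all places.

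Factor the inner product of $\pi$. Write the measure on $T(\A)$ as $C_T\prod_vdt_v$, where almost all $dt_v$ give the maximal compact subgroup volume one. For tempered $\pi_v$, Liu defines a regularized integral
\[
\alpha_v(\phi_v,\phi_v')=\int^*_{R(F_v)}\langle\pi_v(r)\phi_v,\phi'_v\rangle_v\,\overline{\xi_v(r)}\,dr,
\]
and $\alpha_v(\phi_v,\phi_v)\ge0$. For other $\pi_v$ we define $\alpha_v$ by analytic continuation in the inducing parameter; Theorem~\ref{thm:local} shows that this is possible. Put
\[
\alpha_v^\#(\phi_v)=\frac{L_v(1,\tau,\Sym^2)L_v(1,\eta)}{\Delta_v\,L_v(\frac12,\tau\times\chi)}\,|\alpha_v(\phi_v,\phi_v)| .
\]
This equals $1$ for unit spherical vectors at almost all places. The absolute value is superfluous if $\pi_v$ is tempered. It is also superfluous if $n=1$, since the integral then converges and is nonnegative.

\begin{theorem}\label{thm:main}
For every nonzero factorizable $K$-finite $\phi=\bigotimes_v\phi_v\in\pi$,
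\[
\frac{|B(\phi)|^2}{\langle\phi,\phi\rangle}
=\frac{C_T}{2^{r}}\cdot
\frac{\Lambda_F(2)\Lambda_F(4)\cdots\Lambda_F(2n)\,\Lambda(\frac12,\tau\times\chi)}
{\Lambda(1,\tau,\Sym^2)\,\Lambda(1,\eta)}
\prod_v\frac{\alpha_v^\#(\phi_v)}{\langle\phi_v,\phi_v\rangle_v}.
\]
\end{theorem}

For $n=1$, $G$ split and $\chi=1$, the local measures of \cite{Wen} give $C_T=\Lambda(1,\eta)^{-1}$, and we recover \cite[Theorem~1.1]{Wen}. For tempered $\pi$ the theorem is Liu's formula. To our knowledge it is new for every $n\ge3$ and $\chi^2\ne1$. Liu's conjecture also allows $V_0$ to be split or of dimension greater than two; we do not treat those cases. We use the endoscopic classification \cite{Art,Ish}, and so depend on the foundations of those works.

\subsection*{Strategy of the proof}
Let $\cE$ be the leading coefficient at $s=\frac12$ of the Eisenstein series on $\SO_{4n+2}$ induced from $\tau|\det|^s\otimes\chi$. A Fourier coefficient $D\cE$ is a cusp form on $G$. We compute $B(D\cE)$ twice.

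\emph{First computation.} Root exchange turns $B(D\cE)$ into a Whittaker coefficient of a function on $\SL_2$. Up to a cuspidal term, which we show does not contribute, this function is an Eisenstein series at its centre of symmetry. It is therefore determined by the constant term of $\cE$, which contains $2^{-r}L(\frac12,\tau\times\chi)$.

\emph{Second computation.} The spectral expansion of $D\cE$ and a Rankin--Selberg unfolding give $|B|^2$ multiplied by $L(1,\tau,\Sym^2)$.

\emph{Local analysis.} The local factors of the first computation are integrals of a local coefficient against the Plancherel measure. A globalization argument determines this coefficient closely enough to let $s\to\frac12$. In the limit the integral concentrates on the packet of $\tau_v$ and produces $\alpha_v$.

\subsection*{Relation to earlier work}
The representation $\cE$ and its descent $D\cE$ were introduced by Jiang, Liu, Xu and Zhang \cite{JLXZ}, following Ginzburg, Rallis and Soudry \cite{GRS}. They proved nonvanishing results through the nilpotent orbit $[2n,2n,1,1]$, which we also use; see \cite{Yan} for spin groups. The zeta integral is that of Jiang and Zhang \cite{JZ}. The plan of deriving a period formula from a descent and a local identity is due to Lapid and Mao \cite{LM17}. The link between such identities and formal degrees is due to Ichino, Lapid and Mao \cite{ILM}. Our deformation of unipotent groups follows \cite{GGS}, the spectral limit is modelled on that of Beuzart-Plessis \cite{BP21}, and the globalization on \cite[\S16.3]{SV} and \cite[Appendix~A]{ILM}. The unitary analogue of Theorem~\ref{thm:main} is proved in \cite{BPC} by relative trace formulas.

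\subsection*{Organization}
Sections~\ref{sec:space} and~\ref{sec:zeta} set up the groups and the zeta integral. Sections~\ref{sec:first} and~\ref{sec:second} give the two expansions. Sections~\ref{sec:unram} and~\ref{sec:local} contain the unramified calculation and the local identity, and Section~\ref{sec:proof} makes the comparison.

\section{The descent space and standard inputs}\label{sec:space}

\subsection{Coordinates}\label{ss:coord}
Let $V'$ be the orthogonal sum of $V_0$ and the hyperbolic planes $\langle x_i,x_i^*\rangle$, $\langle y_i,y_i^*\rangle$ for $1\le i\le n$. With $b=(e,e)/2$, we take
\[
e=bx_n+x_n^*,\qquad e'=bx_n-x_n^*,\qquad
V=\langle x_i,x_i^*:i<n\rangle\perp Fe\perp V_0 .
\]
Let $H=\SO(V')$. Its Lie algebra is $\mf h=\bigwedge^2V'$, where $(a\wedge c)v=(c,v)a-(a,v)c$. We identify $\mf h$ with its dual by the trace form.

Let $\varphi_0$ be the linear form equal to $1$ on
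\[
x_i\wedge x_{i+1}^*,\quad y_i\wedge y_{i+1}^*\quad(i<n),\qquad x_n\wedge y_n,
\]
and zero on the other standard basis vectors. Define $\varphi$ in the same way, except that $\varphi(y_n\wedge x_n^*)=b$. Write $\psi_\varphi(\exp A)=\psi(\varphi(A))$.

Let $U'\subset H$ and $U\subset G$ be the unipotent radicals attached to the flags of $y_1,\dots,y_n$ and of $x_1,\dots,x_{n-1}$. Then $\psi_\varphi$ is a character of $U'U$, and $\xi=\chi\otimes\psi_\varphi$ on $R$. Since $\varphi(y_n\wedge v)=(v,e')$ for $v\in V\perp Fe'$, the group $G$ fixes $\psi_\varphi|_{U'}$. Thus $U'G$ is a Bessel subgroup of $H\times G$.

Put
\[
X=\langle x_1,\dots,x_n,y_n^*,\dots,y_1^*\rangle,\qquad X^*=\langle x_i^*,y_i:1\le i\le n\rangle .
\]
Let $P=(\GL(X)\times T)N$ be the stabilizer of $X$, with opposite radical $\bar N$. Let $N_0\subset\mathcal M\subset\GL(X)$ be the upper unipotent and mirabolic subgroups for the displayed basis. Then $\psi_\varphi$ is generic on $N_0$ and trivial on $N$. We have $U\subset N_0N$ and
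\[
U'=(U'\cap N_0)\,Y,\qquad Y=U'\cap\bar N,\qquad P\cap G=\GL_{n-1}\cdot R,
\]
where $\GL_{n-1}$ acts on $x_1,\dots,x_{n-1}$. A dimension count shows that $PU'G$ is open in $H$.

Let $\SL_2\subset H$ act in the standard way on every plane $\langle x_i,y_i\rangle$, dually on $\langle x_i^*,y_i^*\rangle$, and trivially on $V_0$. Its Lie algebra is spanned by
\[
\mathsf e_+=\sum x_i\wedge y_i^*,\qquad \mathsf e_-=\sum y_i\wedge x_i^*,
\]
and the element $\mathsf z$ acting by $1,-1,0$ on $X,X^*,V_0$. Its Weyl element $\mathsf w$ exchanges $X$ and $X^*$ and normalizes $N_0$.

Let $\mathsf h\in\mf h$ act by $2(n-i)+1$ on $x_i$ and $y_i$, and by $0$ on $V_0$. The element $\varphi_0$ has $\mathsf h$-weight $-2$ and is regular nilpotent on $X$ and on $X^*$. It belongs to an $\mf{sl}_2$-triple $(\varepsilon,\mathsf h,\varphi_0)$ centralized by $\SL_2\times T$.

\subsection{Measures}
On $G(F_v)$ we use the measure of \cite{HII} attached to $\psi_v$. On unipotent groups we use $\psi_v$ and rational gauge forms, the one on $N$ coming from a pinning. The products are Tamagawa measures. We absorb $C_T$ into one $dt_v$. A place is \emph{good} if it lies outside a sufficiently large finite set, so that it is odd and all of the data above are unramified. At a good place $\operatorname{vol}G(\mf o_v)=\Delta_v^{-1}$. In local arguments we drop $v$ and write $G$ for $G(F_v)$.

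\subsection{Standard inputs}

\noindent\textbf{(S1) Classification} \cite{Art,Ish}, \cite[\S5]{GI}.
Locally, let $\tau$ be a symplectic parameter of dimension $2n$ with exponents in $(-\frac12,\frac12)$. We also write $\tau$ for the associated generic representation of $\GL_{2n}$. It has a finite packet $\Pi_\tau$ on $G$, possibly empty. If $\tau=\rho\oplus\tau_0\oplus\rho^\vee$, the members are the constituents of the representations $\Ind(\rho\otimes\pi_0)$, $\pi_0\in\Pi_{\tau_0}$. These induced representations are irreducible and pairwise inequivalent in two cases: if $\tau_0$ is tempered and $\rho$ has positive exponents, and if $\tau$ is tempered and multiplicity free. In the second case we call $\tau$ and its members \emph{regular}.

Globally, the discrete representations with generic parameter $\tau$ have multiplicity one and components in $\Pi_{\tau_v}$. The exponents of $\tau_v$ are bounded by a constant less than $\frac12$ depending only on $n$ \cite{MS}.

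If a cuspidal representation has, at a place where $G$ splits, a supercuspidal component with irreducible parameter, then its global parameter is generic and cuspidal. To see this, insert a matrix coefficient of that component into the stabilized trace formula. The transfers to proper endoscopic groups vanish, and only parameters with the given localization contribute to the stable term.

\smallskip\noindent\textbf{(S2) Plancherel measure} \cite{HII,ILM,Art,Ish}.
Write $\gamma^*(\rho)$ for the leading Taylor coefficient of $\gamma(t,\rho,\psi)$ at $t=0$. Let $\delta_j,\pi_0$ be discrete series, and suppose that the parameter of $\pi_0$ has $r_0$ irreducible summands. On the family $\Ind(\delta_1|\det|^{ia_1}\otimes\dots\otimes\delta_l|\det|^{ia_l}\otimes\pi_0)$, with parameters $\tau_a$, the Plancherel measure near a regular point is
\[
d\mu=2^{-r_0}\,|\gamma^*(\Sym^2\tau_a)|\prod_j\frac{da_j}{2\pi}.
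\]
This combines the formal degree formula for odd orthogonal groups with the formula for Harish-Chandra's $\mu$-function.

\smallskip\noindent\textbf{(S3) Bessel integrals} \cite{Wal12,Liu,Luo}, \cite[\S15]{GGP}, \cite{JSZ}.
For $R\subset G$ and for $U'G\subset H\times G$, Bessel functionals on an irreducible representation are unique up to scalars. The Bessel integral of a test function extends continuously to the weak Harish-Chandra Schwartz space $\mathcal C^w$; we denote the extension by $\int^*$. On tempered matrix coefficients it gives a nonnegative Hermitian form, equivariant in each variable. The function $\Xi(r)(1+|\varphi(r)|)^{-1}$ is integrable over the Bessel subgroup, where $\Xi$ is Harish-Chandra's function and $\varphi(r)$ is the argument of $\psi$ in the Bessel character.

\smallskip\noindent\textbf{(S4) Unramified values} \cite[Theorem~2.2]{Liu}.
At a good place give the maximal compact subgroups volume one. For unit spherical vectors in tempered representations $\sigma$, $\sigma_0$ of the larger and the smaller group, the Bessel integral is
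\[
\Delta\,\frac{L(\frac12,\sigma\times\sigma_0)}{L(1,\sigma,\mathrm{Ad})L(1,\sigma_0,\mathrm{Ad})}.
\]
Here $\Delta=\Delta_G$ or $\Delta_H$ is attached to the larger group, and $\Delta_{\mathcal G}=q^{\dim\mathcal G}/\#\mathcal G(\mathbb F_q)$. In particular $\Delta_G=\Delta_v$.

\smallskip\noindent\textbf{(S5) Unramified descent} \cite[\S2]{JLXZ}.
Let $v$ be good and let $\tau=\bigoplus_{i=1}^n(\mu_i\oplus\mu_i^{-1})$ be unramified, as in (S1). Let $\Sigma$ be the spherical constituent of $\Ind_P^H(\tau|\det|^{1/2}\otimes\chi)$. Then $\Sigma$ is a subquotient of a representation induced from a character of the parabolic subgroup $Q$ with Levi factor $\GL_2^n\times T$. Its $(U',\psi_\varphi)$-coinvariants are a subquotient of the irreducible principal series $\Ind(\mu_1\otimes\dots\otimes\mu_n)$ of $G$.

\section{The zeta integral}\label{sec:zeta}

\subsection{Sections}
Locally or globally, let $I(s)=\Ind_P^H(\tau|\det|^s\otimes\chi)$. The Whittaker functional of $\tau$ attaches to $f\in I(s)$ a function $W_f$ on $H$, left equivariant under $NN_0T$ by $\psi_\varphi\chi$. For $\Re s\gg0$ put
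\begin{gather*}
\ell(f)=\int_YW_f(y)\overline{\psi_\varphi(y)}\,dy,\qquad \cW_f(g)=\ell(gf)\quad(g\in G),\\
W_{M(s)f}(h)=\int_NW_f(\mathsf w^{-1}uh)\,du .
\end{gather*}
Then $\cW_f(rg)=\xi(r)\cW_f(g)$, and $M(s)\colon I(s)\to I(-s)$ is the standard intertwining operator. At unramified places, $f^\circ$ is the spherical section with $W_{f^\circ}(1)=1$.

Work locally, and put $\Omega=NT\mathcal MU'G$. We call $f$ a \emph{test section} if it is supported in $PU'G$, compactly modulo $P$, and $W_f|_\Omega$ has compact support modulo $NN_0T$. For $\Phi\in C_c^\infty(G)$ put $\Phi^R(g)=\int_R\Phi(rg)\overline{\xi(r)}\,dr$.

\begin{lemma}\label{lem:test}
For every $\Phi\in C_c^\infty(G)$ there are test sections $f_{\Phi,s}\in I(s)$ with $\cW_{f_{\Phi,s}}=\Phi^R$. They depend holomorphically on $s$ and on the inducing parameters of $\tau$.
\end{lemma}

\begin{proof}
The Kirillov model of $\tau$ contains $C_c^\infty(N_0\backslash\mathcal M,\psi_\varphi)$ \cite{Jac,Kem}, and the vector with a given Kirillov function varies holomorphically. At finite places it is a combination of translates of a Howe vector of fixed level. At archimedean places, Jacquet's argument writes each of its derivatives in terms of vectors of the same kind and the infinitesimal character, so its Sobolev norms are locally bounded.

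Hence every smooth equivariant function on $\Omega$ with compact support modulo $NN_0T$ comes from a holomorphic family of test sections. Now $(U'\cap N_0)R\backslash U'G$ is a closed submanifold of $NN_0T\backslash\Omega$, and it fibres over $R\backslash G$ with fibre $Y$. So we can choose this function to have $Y$-integral $\Phi^R$.
\end{proof}

\subsection{Root exchange}\label{ss:exchange}
We use the following form of \cite[Lemma~7.1]{GRS}. Let $\mf a=\mf c\oplus\mf x\oplus\mf y$ be a nilpotent subalgebra with $[\mf a,\mf a]\subset\mf c$ and $\varphi([\mf a,\mf c])=0$. Suppose that $\varphi([\ ,\ ])$ vanishes on $\mf x$ and on $\mf y$, and pairs them perfectly. Then
\[
\mf l\longmapsto\int_{\mf y}\mf l(\exp(y)\,\cdot\,)\,\psi(-\varphi(y))\,dy
\]
is a bijection from continuous $(\mf c+\mf x,\psi_\varphi)$-equivariant functionals to $(\mf c+\mf y,\psi_\varphi)$-equivariant ones. This holds for local or adelic smooth representations of moderate growth. The integrand is a Schwartz function of $y$, uniformly in holomorphic families, and it is supported on integral points for unramified data. The bijection carries the automorphic Fourier coefficient along $\mf c+\mf x$ to the one along $\mf c+\mf y$. The same holds with $\varphi_0$ in place of $\varphi$.

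Let $\mf v_t$ be the sum of the eigenspaces of $\mathsf h+t\mathsf z$ in $\mf h$ with eigenvalue $>1$. For large $t$ it is $\operatorname{Lie}(N_0N)$. We pass from $W_f(1)$ to $\ell(f)$ in three stages.

\emph{Stage I.} Let $t\ge\frac12$ be such that $1$ is an eigenvalue. The eigenspace is $\mf x\oplus\mf y$ with $\mf x\subset\operatorname{Lie}N$ and $\mf y\subset\operatorname{Lie}\bar N$, and
\[
\mf v_{t+0}=\mf v_t+\mf x,\qquad \mf v_{t-0}=\mf v_t+\mf y .
\]
The radical $\mf k_t$ of $\varphi_0([\ ,\ ])$ on $\mf x\oplus\mf y$ consists of lowest weight vectors for $(\varepsilon,\mathsf h,\varphi_0)$. Since $\mf y$ has positive $\mathsf h$-weight, $\mf k_t\subset\mf x$. So we can exchange $\mf v_t+\mf x$ for $\mf v_t+\mf k_t+\mf y$. We do this for decreasing $t$, and forget $\mf k_t$ after each step with $t>\frac12$. Since $\mf k_{1/2}=F\mathsf e_+$, the functional $W_f(1)$ becomes a functional $\mf l_1(f)$ equivariant under $\mf v_{1/4}+F\mathsf e_+$.

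\emph{Stage II.} Let $\mf j$ be the sum of the positive $\mathsf h$-weight spaces. Its weight one part is the symplectic space $\langle x_n,y_n\rangle\wedge V_0$. Hence $\exp(\mf j)\rtimes(\SL_2\times T)$ has a Weil representation $\omega$ attached to $\psi_{\varphi_0}$. The algebras $\mf v_{1/4}$ and $\mf v_{-1/4}$ correspond to the Lagrangians $x_n\wedge V_0$ and $y_n\wedge V_0$. We write $\Psi\in\mathcal S(y_n\wedge V_0)$ and $\widehat\Psi\in\mathcal S(x_n\wedge V_0)$ for one vector in the two Schr\"odinger models. Put
\[
\lambda_{f,\Psi}(g)=\int_{y_n\wedge V_0}\mf l_1(wgf)\,\overline{\omega(g)\Psi(w)}\,dw\qquad(g\in\SL_2).
\]

This function is left invariant under $\exp(F\mathsf e_+)$. Under $\operatorname{diag}(a,a^{-1})$, the functional $W_f(1)$ transforms by $|a|^{2ns+2n^2+n}$. Stage~I contributes the Jacobian $|a|^{2-2n^2}$, and the last integral contributes $\eta(a)|a|^{-1}$. Hence
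\begin{equation}\label{eq:exponent}
\lambda_{f,\Psi}\in\Ind^{\SL_2}(\eta|\cdot|^{2ns+n}).
\end{equation}
For $\Re s\gg0$ put
\[
\mf l_2(f)=\iint\mf l_1\bigl(w\exp(x\mathsf e_-)f\bigr)\psi(-bx)\,dw\,dx .
\]
This is equivariant under $(\mf v_{-1/4}+F\mathsf e_-,\psi_\varphi)$, and Parseval's formula gives
\begin{equation}\label{eq:parseval}
\int\lambda_{f,\Psi}(\exp x\mathsf e_-)\,\psi(-bx)\,dx
=\int_{x_n\wedge V_0}\mf l_2(w'f)\,\overline{\widehat\Psi(w')}\,dw' .
\end{equation}

\emph{Stage III.} At $t=-\frac12$ the eigenspace for $1$ is spanned by the $x_j\wedge y_{j+1}^*$ and the $y_i\wedge x_i^*$. The pairing between them is $\pm(\delta_{ij}-\delta_{i,j+1})$, with radical $F\mathsf e_-$. One exchange therefore leads from $\mf v_{-1/4}+F\mathsf e_-$ to $\mf v_{-1}$.

Next let $1\le d<n$. Give $x_j$ the weight $2(n-j)$ for $j<n$, give $y_i$ the weight $2(n-i)+2d+1$, and give their duals the opposite weights. Give $Fe\perp V_0$ the weight $0$ and $e'$ the weight $1-2d$. Vectors with nonzero inner product have total weight $\le0$, so this defines a Lie algebra filtration on $\mf h$. The form $\varphi$ vanishes in weights $\ge3$. Let $\mf c_d$ be the part of weight $\ge2$. With the convention $y_{n+1}^*=e'$, the part of weight one is the sum of
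\[
\mf x_d=\langle x_j\wedge y^*_{j+d+1}:j\le n-d\rangle,\qquad
\mf y_d=\langle y_{j+d}\wedge x_j^*:j\le n-d\rangle .
\]
Both are abelian, and their pairing is bidiagonal with nonzero diagonal. Moreover
\[
\mf c_1+\mf x_1=\mf v_{-1},\qquad
\mf c_d+\mf y_d=\mf c_{d+1}+\mf x_{d+1},\qquad
\mf c_{n-1}+\mf y_{n-1}=\operatorname{Lie}(U'U).
\]
So these exchanges end at $U'U$. For $n=1$ we already have $\mf v_{-1}=\operatorname{Lie}U'$.

All three stages commute with $T$. The spaces integrated over make up $\operatorname{Lie}Y$, so by Fubini's theorem Stage~III carries $\mf l_2$ to $\ell$ when $\Re s\gg0$.

\begin{lemma}\label{lem:ell}
Locally, $\ell$ extends to a family of continuous functionals which is entire in $s$ and holomorphic in the inducing parameters of $\tau$. At a good place $\ell(f^\circ)=L(2ns+n+1,\eta)^{-1}$. Globally, $\ell$ is holomorphic at $s=-\frac12$, where it equals $L^S(1,\eta)^{-1}\prod_{v\in S}\ell_v$ on sections equal to $f^\circ$ outside $S$.
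\end{lemma}

\begin{proof}
Stages I and III converge for all $s$. By the Dixmier--Malliavin theorem, a holomorphic family $f$ is a finite sum of families $\int w'f_i\,\overline{\widehat\Psi_i(w')}\,dw'$. Then \eqref{eq:parseval} expresses $\mf l_2(f)$ through Jacquet integrals for $\SL_2$. These are entire, and \eqref{eq:exponent} gives their unramified value.
\end{proof}

\subsection{The Eisenstein series and its residue}
Let $\tau=\tau_1\boxplus\dots\boxplus\tau_r$ be a global generic parameter, realized by Eisenstein series on $\GL(X)$. Let $\Eis(f,s)$ be the Eisenstein series on $H$ attached to a holomorphic section $f$ of $I(s)$. For a function $\mathcal F$ on $[H]$ put
\[
D\mathcal F(g)=\int_{[U']}\mathcal F(ug)\overline{\psi_\varphi(u)}\,du\qquad(g\in G(\A)).
\]
For a cusp form $\phi$ on $G$, the zeta integral is
\[
Z(f,\phi;s)=\langle D\Eis(f,s),\phi\rangle .
\]
It is meromorphic in $s$, and continuous in $f$ and $\phi$.

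From now on $S$ is a finite set of places, outside which the places are good and $\tau$ is unramified. If $f=f^\circ$ outside $S$, the Gindikin--Karpelevich formula gives
\begin{equation}\label{eq:GK}
M(s)f=\frac{L^S(s,\tau\times\chi)\,L^S(2s,\tau,\wedge^2)}{L^S(s+1,\tau\times\chi)\,L^S(2s+1,\tau,\wedge^2)}\;M_S(s)f_S\otimes f^\circ .
\end{equation}
By the bound on exponents, $M_v(\frac12)$ converges, and its image $\Sigma_v$ is the irreducible Langlands quotient.

The constant term of $\Eis(f,s)$ along $P$ is a sum over the subsets $J$ of $\{1,\dots,r\}$. The term of $J$ is an Eisenstein series on $\GL(X)$ in which the $\tau_i$ with $i\in J$ have been reflected. Since the $\tau_i$ are distinct, its only poles at $s=\frac12$ come from $L(2s,\tau_i,\wedge^2)$, $i\in J$ \cite{MW}. Thus it has a pole of order at most $\#J$. It follows that
\[
\cE(f)=\lim_{s\to1/2}(s-\tfrac12)^r\Eis(f,s)
\]
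exists, and that its constant term along $P$ is
\[
f^\vee=\lim_{s\to1/2}(s-\tfrac12)^rM(s)f\in\bigotimes\nolimits_v\Sigma_v\subset I(-\tfrac12).
\]
The form $\cE(f)$ is determined by $f^\vee$, because its cuspidal support lies in the Levi factor of $P$.

\section{The first expansion}\label{sec:first}

\begin{lemma}\label{lem:vanish}
The Fourier coefficient of $\cE(f)$ along $(\mf v_{1/4}+F\mathsf e_+,\varphi_0)$ is $\mf l_1(f^\vee)$.
\end{lemma}

\begin{proof}
The coefficient along $N_0N$ is $W_{f^\vee}(1)$. We must show that nothing is lost in Stage~I when $\mf k_t$ is forgotten. So let $t>\frac12$, and let $\varphi'$ be a rational linear form on $\mf x$ that is nonzero on $\mf k_t$. We claim that the coefficient of $\cE(f)$ along $\mf a=\mf v_t+\mf k_t+\mf y$ for $\varphi_0+\varphi'$ vanishes.

Suppose not, and choose $v\notin S$. By (S5), a representation induced from a character of $Q(F_v)$ has a nonzero equivariant functional for this character of $\exp\mf a$. By the Bernstein--Zelevinsky localization principle, $\varphi_0+\varphi'$ vanishes on the intersection of $\mf a$ with a conjugate of $\operatorname{Lie}Q$. Hence it is the restriction of an element $\zeta$ of a conjugate of the nilradical of $Q$. As $Q$ stabilizes a flag with $2n+1$ steps, $\zeta^{2n+1}=0$ on $V'$. In the grading by $\mathsf h+t\mathsf z$ we have
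\[
\zeta=\varphi_0+\zeta_{-1}+(\text{terms of degree}>-1),
\]
where $\varphi_0$ has degree $-2$, and $\zeta_{-1}$ has degree $-1$ and restricts to $\varphi'$ on $\mf k_t$. Note that $\varphi_0^{2n}=0$.

As $\mf{sl}_2$-modules, $\bigwedge^2X$ has highest weights $0,4,\dots,4n-4$, and $X\wedge V_0$ is isotypic of highest weight $2n-1$. This leaves two cases with $\mf k_t\neq0$.

\emph{Case $t=2j+\frac12$ with $1\le j<n$.} The part of $\zeta^{2n+1}$ of degree $-4n-1$ is $\sum_i\varphi_0^i\zeta_{-1}\varphi_0^{2n-i}$. The $\bigwedge^2X^*$-component of $\zeta_{-1}$ is $c\,\varepsilon^{2j}\mathsf e_-+[\varphi_0,A]$ with $c\ne0$. The commutator contributes zero to the sum. So the block of the sum from $X$ to $X^*$ is
\[
c\,\mathsf e_-\sum_i\varphi_0^i\,\varepsilon^{2j}\,\varphi_0^{2n-i}.
\]
Apply it to the highest weight vector $x_1$. The terms with $1\le i\le2n-2j$ are positive multiples of the nonzero vector $c\,\mathsf e_-\varphi_0^{2n-2j}x_1$, and the other terms vanish. This is a contradiction.

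\emph{Case $t=2n$.} Here $\zeta_{-1}=y_1\wedge w$ with $0\neq w\in V_0(F)$. The passage from $x_1$ to $x_1^*$ lowers the degree by $8n-2$. A word of length $4n$ achieving this has at most two letters other than $\varphi_0$. It has at least two, because $\varphi_0^{2n}=0$. Both must then be $\zeta_{-1}$, and the only such word that contributes is $\varphi_0^{2n-1}\zeta_{-1}^2\varphi_0^{2n-1}$. So the coefficient of $x_1^*$ in $\zeta^{4n}x_1$ is a nonzero multiple of $(w,w)$. Since $V_0$ is anisotropic over $F$, this is again a contradiction.
\end{proof}

\begin{lemma}\label{lem:sl2}
Let $\mathcal F$ be a smooth function of uniform moderate growth on $[\SL_2]$ whose constant term $\lambda$ lies in $\Ind(\eta)$. Then $\mathcal F-\frac12\Eis(\lambda)$ is cuspidal.
\end{lemma}

\begin{proof}
We may assume that $\mathcal F$ is $K$-finite and orthogonal to cusp forms. It is then determined by $\lambda$, so it is an automorphic form. By \cite{Fr} it equals $\operatorname{Res}_{z=0}\Eis(a(z),z)$ for a meromorphic section $a(z)$ of $\Ind(\eta|\cdot|^z)$. Let $M$ denote the intertwining operator of $\SL_2$, and put $a'(z)=a(z)-M(-z)a(-z)$. The constant term of $\mathcal F$ is $\operatorname{Res}_{z=0}a'(z)$. It has no logarithmic terms, so $a'$ has at most a simple pole, with residue $\lambda$. From $M(z)a'(z)=-a'(-z)$ we get $M(0)\lambda=\lambda$. Thus $\Eis(\lambda)$ has constant term $2\lambda$.
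\end{proof}

Let $L^{S,*}(1,\tau,\wedge^2)$ be the coefficient of $(s-1)^{-r}$ at $s=1$, and put
\[
\mathcal C=\frac{L^{S,*}(1,\tau,\wedge^2)}{L^S(\frac32,\tau\times\chi)\,L^S(2,\tau,\wedge^2)}\ne0 .
\]

\begin{proposition}\label{prop:first}
We have $B(D\cE(f))=\ell(f^\vee)$. For factorizable $f$ equal to $f^\circ$ outside $S$, this reads
\[
B(D\cE(f))=2^{-r}\,\mathcal C\,\frac{L^S(\frac12,\tau\times\chi)}{L^S(1,\eta)}\prod_{v\in S}\ell_v\bigl(M_v(\tfrac12)f_v\bigr).
\]
\end{proposition}

\begin{proof}
Let $\mf m(f^\vee)$ be the Fourier coefficient of $\cE(f)$ along $(\mf v_{-1/4}+F\mathsf e_-,\varphi)$, integrated against $\bar\chi$ over $[T]$. Stage~III carries $\mf m$ to $B(D\cE(f))$, and $\mf l_2$ to $\ell$. So we must show that $\delta=\mf m-\mf l_2$ vanishes on $\bigotimes_v\Sigma_v$.

Let $\theta_\Psi$ be the theta series of $\omega$. Consider the Fourier--Jacobi coefficient
\[
\mathcal F(g)=\int_{[T]}\int_{[\exp\mf j]}\cE(f)(ugt)\,\overline{\theta_\Psi(ugt)\chi(t)}\,du\,dt\qquad(g\in\SL_2(\A)).
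\]
Unfold $\theta_\Psi$ in the first Schr\"odinger model. By Lemma~\ref{lem:vanish} and $\operatorname{vol}[T]=2$, the constant term of $\mathcal F$ along $\mathsf e_+$ is $2\lambda_{f^\vee,\Psi}$. It lies in $\Ind(\eta)$, by \eqref{eq:exponent} at $s=-\frac12$. Lemma~\ref{lem:sl2} gives
\[
\mathcal F=\Eis(\lambda_{f^\vee,\Psi})+\mathcal F_0,\qquad\mathcal F_0\ \text{cuspidal}.
\]
Now unfold $\theta_\Psi$ in the second model, and take the Fourier coefficient along $\exp(x\mathsf e_-)$ for the character $\psi(bx)$. For the Eisenstein series this coefficient is given by \eqref{eq:parseval}. So the coefficient of $\mathcal F_0$ is
\begin{equation}\label{eq:cusp}
g\longmapsto\int\delta(w'gf^\vee)\,\overline{\widehat{\omega(g)\Psi}(w')}\,dw' .
\end{equation}

By (S5) and (S3), for $v\notin S$ the $U'R$-equivariant functionals on $\Sigma_v$ form a space of dimension at most one. It is spanned by $\ell_v$, since $\ell_v(f^\circ)\ne0$. Reversing Stage~III, we see that $\delta$ is a multiple of $\mf l_{2,v}$ in the $v$-th variable. Hence, by \eqref{eq:parseval}, the function \eqref{eq:cusp} is a Whittaker function of $\Ind(\eta_v)$ in the variable $g_v$.

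If $\delta\ne0$, we can choose the data so that \eqref{eq:cusp} is nonzero. It then has the Hecke eigenvalues of $\Ind(\eta)$ at almost all places. The expansion of $\mathcal F_0$ in cuspidal representations converges absolutely. By the Stone--Weierstrass theorem applied to the Hecke algebra, one of these representations has the same eigenvalues. Its partial adjoint $L$-function would be $\zeta^S(s)L^S(s,\eta)^2$, which has a pole at $s=1$. This is impossible for a cuspidal representation, so $\delta=0$.

The displayed formula now follows from \eqref{eq:GK} and Lemma~\ref{lem:ell}. The factor $2^{-r}$ comes from the argument $2s$ of the exterior square.
\end{proof}

\section{The second expansion}\label{sec:second}

Let $\phi$ belong to a cuspidal representation $\pi'$ of $G(\A)$. For $\Re s\gg0$, the unfolding of \cite[\S4]{JZ} reads
\begin{equation}\label{eq:unfold}
Z(f,\phi;s)=\int_{R(\A)\backslash G(\A)}\cW_f(g)\,\overline{B(\pi'(g)\phi)}\,dg .
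\end{equation}
Only the open double coset $PU'G$ contributes, and the Fourier expansion along $\GL_{n-1}$ replaces $P\cap G$ by $R$.

Let $\Phi=\bigotimes_{v\in S}\Phi_v$ and $f_\Phi=\bigotimes_{v\in S}f_{\Phi_v,s}\otimes f^\circ$, and suppose that $\phi$ is spherical outside $S$. We use the unramified calculation of Theorem~\ref{thm:unram}, whose proof is purely local. With $\Delta^S=\prod_{v\notin S}\Delta_v$, it gives
\begin{equation}\label{eq:euler}
Z(f_\Phi,\phi;s)=\frac{L^S(s+\frac12,\pi'\times\tau)}{\Delta^S\,L^S(s+1,\tau\times\chi)\,L^S(2s+1,\tau,\wedge^2)}\;\overline{B(\pi'(\bar\Phi)\phi)} .
\end{equation}
This holds for all $s$ by meromorphic continuation.

\begin{proposition}\label{prop:second}
If $\Phi$ is left and right $K$-finite, then
\[
B(D\cE(f_\Phi))=\mathcal C\,\frac{L^S(1,\tau,\Sym^2)}{\Delta^S}\sum_{\pi'}\sum_{\phi}B(\phi)\,\overline{B(\pi'(\bar\Phi)\phi)} .
\]
Here $\pi'$ runs over the finitely many cuspidal representations with parameter $\tau$ that are unramified outside $S$. The vector $\phi$ runs over a $K$-finite orthonormal basis of the part of $\pi'$ that is spherical outside $S$.
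\end{proposition}

\begin{proof}
By (S5), $D\cE(f_\Phi)$ has the Hecke eigenvalues of $\tau$ outside $S$. It is cuspidal: see \cite{JLXZ} for $r=1$ and \cite{Yan} for isobaric sums. Indeed, a nonzero constant term would give a cuspidal representation of a proper Levi subgroup with these eigenvalues. This contradicts the Jacquet--Shalika classification, because the $\tau_i$ are distinct and self-dual.

Expand $D\cE(f_\Phi)$ spectrally. Its coefficients are the limits of $(s-\frac12)^r$ times \eqref{eq:euler}. They are as stated, since $L^S(s,\tau\times\tau)=L^S(s,\tau,\Sym^2)L^S(s,\tau,\wedge^2)$.
\end{proof}

\section{The tempered integral and the unramified calculation}\label{sec:unram}

In this section $F$ is local and $\tau$ is tempered. For tempered $\pi$, (S3) allows us to write $\alpha(\phi,\phi')=\beta(\phi)\overline{\beta(\phi')}$, where $\beta$ is a Bessel functional, possibly zero. Put
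\[
J_\pi(\Phi)=\sum_\phi\alpha(\phi,\pi(\bar\Phi)\phi),
\]
the sum being over an orthonormal basis. The Plancherel expansion of a test function converges absolutely in $\mathcal C^w(G)$. Hence $\Phi^R(1)=\int J_\pi(\Phi)\,d\mu(\pi)$, and $J_\pi(\Phi)$ is continuous and rapidly decreasing in $\pi$.

\subsection{The open orbit}
We define the inner product on $\tau$ by integration over $N_0\backslash\mathcal M$, and that on $I(s)$ by integration over $Y\times(P\cap G)\backslash G$. The next lemma is of the type used in \cite{Wal12} to study Bessel integrals under induction.

\begin{lemma}\label{lem:mackey}
Let $s\in i\mathbb R$ and $f,f'\in I(s)$, with $f'$ a test section. Then
\[
\int^*_{U'}\langle uf,f'\rangle\,\overline{\psi_\varphi(u)}\,du=\int_{R\backslash G}\cW_f(g)\,\overline{\cW_{f'}(g)}\,dg .
\]
\end{lemma}

\begin{proof}
Let $a(t)$ scale $y_i$ by $t^{n+1-i}$. Conjugation by $a(t)$ multiplies $\varphi|_{U'}$ by $t$ and commutes with $G$. So it suffices to prove the identities for the characters $\psi(t\varphi)$ after integration against an arbitrary $\kappa(t)\in C_c^\infty(F^\times)$. The left side then becomes
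\[
\int_{(P\cap G)\backslash G}\int_{Y\times Y}\int_{U'\cap N_0}
\langle\tau(u)f(yg),f'(y'g)\rangle\,
\widehat\kappa\bigl(\varphi(u)+\varphi(y)-\varphi(y')\bigr)\,du\,dy\,dy'\,dg .
\]
Bound the matrix coefficient of $\tau$ by the $\Xi$-function of $\GL(X)$, which induces to that of $H$. The integral then converges absolutely by (S3).

Now let $f$ vary in a flat family in $I(s)$, and let $f'\in I(-\bar s)$ have fixed $W_{f'}|_\Omega$. The variables $g,y'$ stay in compact sets, and the $\GL(X)$-part of the Iwasawa decomposition of $y\in\bar N$ has $|\det|\le1$. So the integral is holomorphic for $\Re s>0$ and continuous up to $\Re s=0$. The right side is entire by Lemma~\ref{lem:ell}. We may therefore assume $\Re s\gg0$, when the integral defining $\ell$ converges absolutely.

The group $U'\cap N_0$ consists of the last $n$ columns of $N_0$. Fourier inversion along these columns, as in \cite[Lemma~4.4]{LM15}, turns the inner product over $N_0\backslash\mathcal M$ into an integral of the two Whittaker functions over $(N_0\cap\GL_{n-1})\backslash\GL_{n-1}$. This integral has compact support, because $f'$ is a test section. It combines with the integral in $g$ to give one over $R\backslash G$, and the integrals over $y,y'$ produce $\cW_f$ and $\overline{\cW_{f'}}$.
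\end{proof}

Let $\tau$ be regular. For $s\in i\mathbb R$ outside a discrete set, $I(s)$ is irreducible and $M(s)$ is holomorphic. For such $s$ consider the Hermitian form
\[
\alpha'(f,\phi;f',\phi')=\int^*_{U'G}\langle ugf,f'\rangle\,\overline{\langle\pi(g)\phi,\phi'\rangle}\;\overline{\psi_\varphi(u)}\,du\,dg .
\]
It has rank at most one, by (S3). On the test sections of Lemma~\ref{lem:test} we have
\[
\alpha'(f_{\Phi,s},\phi;f_{\Phi',s},\phi')=\overline{\alpha(\pi(\bar\Phi)\phi,\pi(\bar\Phi')\phi')} .
\]
Indeed, both sides are continuous functionals of the matrix coefficient in $\mathcal C^w(G)$, and they agree on $C_c^\infty(G)$ by Lemma~\ref{lem:mackey}.

If $\beta\ne0$, it follows that $\alpha'=Z_s\otimes\overline{Z_s}$, where $Z_s$ is the unique equivariant functional on $I(s)\otimes\bar\pi$ with
\begin{equation}\label{eq:Znorm}
Z_s(f_{\Phi,s},\phi)=\overline{\beta(\pi(\bar\Phi)\phi)} .
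\end{equation}
If $\beta=0$, then $\alpha'$ vanishes whenever $f'$ is a test section, and we put $Z_s=0$.

For $c\in C_c^\infty(G)$, evaluate $\int^*\langle ugf,f_{\Phi',s}\rangle\,\overline{c(g)\psi_\varphi(u)}$ by Lemma~\ref{lem:mackey} and by the Plancherel expansion of $c$. Every $\Theta\in C_c^\infty(G)$ is a finite sum of convolutions $\bar\Phi'*\bar c$. We obtain, for all $f\in I(s)$,
\begin{equation}\label{eq:inversion}
\int_G\cW_f(g)\Theta(g)\,dg=\int\sum_\phi Z_s(f,\phi)\,\beta(\pi(\Theta)\phi)\,d\mu(\pi).
\end{equation}

\subsection{The unramified calculation}
The following result gives the Euler factor stated in \cite[\S4]{JZ}. We include a proof that covers the inert places as well.

\begin{theorem}\label{thm:unram}
At a good place, let $\tau$ be unramified and symplectic, not necessarily tempered. Normalize $\operatorname{vol}G(\mf o)=1$. Then $\cW_{f^\circ}=\sum_{j\ge0}q^{-js}h_j^R$, where the spherical Hecke functions $h_j$ have Satake transforms given by
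\[
\sum_{j\ge0}\widehat h_j(\pi)\,q^{-js}=\mathcal L(s,\pi):=\frac{L(s+\frac12,\pi\times\tau)}{L(s+1,\tau\times\chi)\,L(2s+1,\tau,\wedge^2)} .
\]
\end{theorem}

\begin{proof}
\emph{1. Support.} The dependence of $W_{f^\circ}(h)$ on $s$ is through $\nu(h)^{-s}$, where $\nu(h)=\|h^{-1}(x_1\wedge\dots\wedge y_1^*)\|$. Write $g\in G$ as $umg_0k$, with $u\in U$, $m=\operatorname{diag}(m_1,\dots,m_{n-1})$, $g_0\in\SO(Fe\perp V_0)$ and $k\in G(\mf o)$. For $y\in Y$, the component containing every $y_i^*$ and no $y_i$ shows that
\[
\nu(yg)\ge\|g^{-1}(x_1\wedge\dots\wedge x_n)\|=|m_1\cdots m_{n-1}|^{-1}\,\|g_0^{-1}e\| .
\]
On the support of a spherical $(R,\xi)$-equivariant function we have
\[
|m_1|\le\dots\le|m_{n-1}|\le\|g_0^{-1}e\|^{-1}\le1 .
\]
There the lower bound for $\nu(yg)$ is at least $1$, is proper modulo $R$, and equals $1$ only on $R\,G(\mf o)$. Also $\nu(y)=1$ only for $y\in Y(\mf o)$. Thus $\cW_{f^\circ}=\sum_{j\ge0}q^{-js}\cW_j$, with $\cW_j$ compactly supported modulo $R$ and $\cW_0=\mathbf 1_{G(\mf o)}^R$. The $\cW_j$ are polynomial in the Satake parameters of $\tau$, so we may assume that $\tau$ is regular tempered.

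\emph{2. Absolute values.} For tempered unramified $\pi$ with unit spherical vector $\phi^\circ$, write $Z_s(f^\circ,\phi^\circ)=\zeta(s,\pi)\overline{\beta(\phi^\circ)}$. For gauge measures, the spherical Whittaker function has squared norm $L(1,\tau\times\tau)/\Delta_{\GL_{2n}}$, and $P\backslash H$ has mass $\Delta_{\GL_{2n}}L(1,\eta)/\Delta_H$. Our measure on $R\backslash G$ is $\Delta_G/L(1,\eta)$ times the gauge measure. Hence
\[
\|f^\circ\|^2=L(1,\tau\times\tau)\,\Delta_G/\Delta_H .
\]
For $s\in i\mathbb R$ we also have
\begin{align*}
L(1,I(s),\mathrm{Ad})&=L(1,\tau\times\tau)L(1,\eta)\,|L(s+1,\tau\times\chi)L(2s+1,\tau,\wedge^2)|^2,\\
L(\tfrac12,I(s)\times\pi)&=L(\tfrac12,\pi\times\chi)\,|L(s+\tfrac12,\pi\times\tau)|^2 .
\end{align*}
Applying (S4) to $\alpha'$ and to $\alpha$ gives $|\zeta(s,\pi)|=|\mathcal L(s,\pi)|$.

\emph{3. Conclusion.} By \eqref{eq:inversion},
\[
\cW_{f^\circ}(g)=\int\zeta(s,\pi)\,\alpha(\pi(g)\phi^\circ,\phi^\circ)\,d\mu(\pi).
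\]
This transform is injective on bounded functions of $\pi$, and it sends $\widehat h$ to $h^R$. Take Fourier coefficients in $s$. By Step~1, for almost all $\pi$ the function $\zeta$ extends to a bounded holomorphic function on the disc $|q^{-s}|<1$, with value $1$ at the centre. The same then holds for $\zeta/\mathcal L$, which has modulus one on the boundary. By the maximum principle $\zeta=\mathcal L$, and so $\cW_j=h_j^R$.
\end{proof}

\section{The local residue identity}\label{sec:local}

Let $S$ be a finite set containing every place that is not good.

\begin{theorem}\label{thm:local}
There are constants $c_v$, $v\in S$, with $\prod_{v\in S}|c_v|=1$ and the following property. Let $\tau$ be a symplectic parameter over $F_v$ with exponents in $(-\frac12,\frac12)$. The forms $\alpha$ on the members of $\Pi_\tau$ exist by analytic continuation from the tempered axis, and there are signs $\epsilon_\pi$ such that
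\begin{equation}\label{eq:local}
\ell\bigl(M(\tfrac12)f_{\Phi,1/2}\bigr)=c_v\sum_{\pi\in\Pi_\tau}\epsilon_\pi J_\pi(\Phi)
\end{equation}
for all left and right $K$-finite $\Phi\in C_c^\infty(G(F_v))$.
\end{theorem}

\subsection{The local coefficient}
Let $\mathcal T_v$ be the set of pairs $(\pi,\tau)$ of regular tempered data with $\alpha\ne0$ on $\pi$. The parameter of $\pi$ need not be $\tau$. By uniqueness there is a scalar $\Gamma$ with
\[
Z_{-s}(M(s)f,\phi)=\Gamma(s,\pi,\tau)\,Z_s(f,\phi),
\]
for $s\in i\mathbb R$ outside a discrete set depending on $\tau$. It is a quotient of two values of $\alpha'$ on continuous families, so it is continuous in $(s,\pi,\tau)$. Put
\[
u_v(s,\pi,\tau)=\Gamma(s,\pi,\tau)\,\frac{\gamma(s,\tau\times\chi)\,\gamma(2s,\tau,\wedge^2)}{\gamma(s+\frac12,\pi\times\tau)} .
\]

We have $M(-s)=M(s)^*$, and $M(s)^*M(s)=|\gamma(s,\tau\times\chi)\gamma(2s,\tau,\wedge^2)|^{-2}$ by \cite{Sh,CST}. The form $\alpha'$ is preserved by unitary intertwining operators. All the parameters in these gamma factors are self-dual with trivial determinant. It follows that
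\begin{equation}\label{eq:unit}
|u_v(s)|=1,\qquad u_v(s)u_v(-s)=1 .
\end{equation}
Apply \eqref{eq:inversion} to $M(s)f_{\Phi,s}$ and let $\Theta$ tend to the Dirac measure. Since $|\Gamma|$ does not depend on $\pi$, we get
\begin{equation}\label{eq:spectral}
\ell(M(s)f_{\Phi,s})=\int\Gamma(s,\pi,\tau)\,J_\pi(\Phi)\,d\mu(\pi).
\end{equation}

\begin{lemma}\label{lem:globalize}
Let $v_0,v_1\notin S$ be distinct, with $v_0$ split in $E$. Let $\sigma$ be a supercuspidal representation of $G(F_{v_0})$ with irreducible parameter. Any element of $\prod_{v\in S}\mathcal T_v$ is a limit of elements that are the $S$-components of global pairs $(\pi,\tau)$ with these properties:
\begin{enumerate}
\item $\pi$ is cuspidal with generic parameter, and $B\ne0$ on $\pi$;
\item $\tau$ is cuspidal and symplectic;
\item both are unramified outside $S\cup\{v_0,v_1\}$, $\pi_{v_0}=\sigma$, and $\tau_{v_0}$ is the parameter of $\sigma$.
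\end{enumerate}
\end{lemma}

\begin{proof}
Since $E$ splits at $v_0$, we have $\alpha\ne0$ on $\sigma$ by Waldspurger's proof of the local Gross--Prasad conjecture (see \cite{Wal12} and its sequels). Choose a matrix coefficient $\Phi_{v_0}$ of $\sigma$ with $\Phi_{v_0}^R\ne0$. Take $\Phi_S$ arbitrary, $\Phi_{v_1}$ the characteristic function of a small open subgroup, and the unit element elsewhere. The series $\sum_{R(F)\backslash G(F)}\Phi^R(\gamma g)$ is cuspidal. It lies in the closed span of the cuspidal representations that satisfy (3) and have $B\neq0$.

As $[R]$ is compact, only finitely many $\gamma\in G(F)$ contribute to its matrix coefficients on a given compact subset of $G(F_S)$. Shrinking the subgroup at $v_1$ leaves only $\gamma\in R(F)$. The matrix coefficient is then a positive multiple of that of $\Phi_S^R$. Hence $L^2(R(F_S)\backslash G(F_S),\xi)$ is weakly contained in the span above. Its support contains the given representations, because $\alpha\neq0$ on a neighbourhood of them. So these are Fell limits of the components of global representations $\pi^{(j)}$, which have generic parameters by (S1).

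Fix $v\in S$ and pass to a subsequence. By (S1), $\pi_v^{(j)}$ is a constituent of a representation induced from fixed discrete data twisted by $\lambda_j$. The $\lambda_j$ converge to some $\lambda$ with exponents less than $\frac12$. The Fell limit is a constituent of the representation induced at $\lambda$, and by (S1) all its constituents have the parameter attached to $\lambda$. This parameter is therefore tempered and multiplicity free. A nearby Hermitian parameter has each summand Hermitian, so it is tempered. Thus the $\pi_v^{(j)}$ are eventually regular tempered, and they converge in their parameters.

To obtain $\tau$, apply the same argument to the split form of $G$, with $R$ replaced by the trivial group, and transfer to $\GL_{2n}$.
\end{proof}

\begin{proposition}\label{prop:rigid}
There are meromorphic functions $u_v^0$ on $\mathbb C$, $v\in S$, whose product is a constant of modulus one, such that
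\[
u_v(s,\pi,\tau)=\epsilon(\pi,\tau)\,u_v^0(s)\qquad\text{on }\mathcal T_v ,
\]
with $\epsilon(\pi,\tau)=\pm1$ locally constant.
\end{proposition}

\begin{proof}
Take a global pair from Lemma~\ref{lem:globalize}, and put $S'=S\cup\{v_0,v_1\}$. For generic $s\in i\mathbb R$, the global zeta integral is an equivariant functional on $I(s)\otimes\bar\pi$. By (S3) and \eqref{eq:euler}, on vectors spherical outside $S'$ it is a ratio of partial $L$-functions times a product of local functionals normalized as in \eqref{eq:Znorm}, with $\beta$ a local factor of $B$.

This defines $\Gamma$ and $u$ at $v_0$ and $v_1$ as well, whether or not the components there are tempered. At these places they depend only on $q_{v_i}^{-s}$. Each local $\Gamma$ is a quotient of two global zeta integrals, so it is meromorphic on $\mathbb C$.

Combine $\Eis(f,s)=\Eis(M(s)f,-s)$ with \eqref{eq:GK}, \eqref{eq:euler} and the functional equations of the three $L$-functions. The result is
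\[
\prod_{v\in S'}u_v(s)=1 .
\]
Hence $u_{v_0}(s)\prod_{v\in S}u_v(s)$ has period $2\pi i/\log q_{v_1}$. The factor $u_{v_0}$ depends only on $\sigma$. By Lemma~\ref{lem:globalize} and continuity, the periodicity holds for every element of $\prod_{v\in S}\mathcal T_v$.

Two choices of $v_1$ with different residue characteristics give incommensurable periods, so this function of $s$ is constant. Thus $\prod_{v\in S}u_v(s)$ has period $2\pi i/\log q_{v_0}$. Varying $v_0$ in the same way shows that $\prod_{v\in S}u_v(s)$ is constant, for every element of $\prod_{v\in S}\mathcal T_v$.

Each $\mathcal T_v$ is nonempty, since $L^2(R\backslash G,\xi)\ne0$. Define the $u_v^0$ to be the functions $u_v$ of one fixed global pair. Changing the data at a single place shows that $u_v/u_v^0$ does not depend on $s$. By \eqref{eq:unit} its square is $1$, and it is continuous in $(\pi,\tau)$.
\end{proof}

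\subsection{The spectral limit}

\begin{lemma}\label{lem:limit}
Let $\tau$ be regular tempered. Let $k$ be a measurable, bounded and rapidly decreasing function on the tempered dual of $G$, continuous at the members of $\Pi_\tau$. Then
\[
\lim_{t\to0^+}\gamma(2t,\tau,\wedge^2)\int\frac{k(\pi)}{\gamma(t,\pi\times\tau)}\,d\mu(\pi)=\pm\sum_{\pi\in\Pi_\tau}k(\pi),
\]
with a sign depending only on $\tau$.
\end{lemma}

\begin{proof}
The parameter $\tau$ has $r_0$ self-dual summands and $l$ dual pairs of other summands, all distinct. So
\[
\gamma(2t,\tau,\wedge^2)\sim\gamma^*(\wedge^2\tau)\,(2t)^{r_0+l}.
\]
Near a member of $\Pi_\tau$, in the coordinates of (S2),
\[
\gamma(t,\tau_a\otimes\tau)=t^{r_0}\prod_{j=1}^l(t^2+a_j^2)\cdot\bigl(\gamma^*(\tau\otimes\tau)+o(1)\bigr)
\]
as $(t,a)\to0$. The kernel $2t\,da/2\pi(t^2+a^2)$ is an approximate identity. By (S2), a neighbourhood of this member $\pi$ contributes in the limit
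\[
\frac{2^{r_0}\gamma^*(\wedge^2\tau)\cdot2^{-r_0}|\gamma^*(\Sym^2\tau)|}{\gamma^*(\tau\otimes\tau)}\,k(\pi)
=\frac{|\gamma^*(\Sym^2\tau)|}{\gamma^*(\Sym^2\tau)}\,k(\pi).
\]
The number $\gamma^*(\Sym^2\tau)$ is real, so the factor is a sign.

Now consider a point of the tempered dual with parameter $\tau'\ne\tau$. Let $\rho$ be one of the $r_0+l$ summands of $\tau$, taken up to duality. Let $a_1,\dots,a_m$ be the local coordinates belonging to the $\GL$-factors equal to $\rho$, after dualizing them if necessary.

If $\rho$ occurs in the parameter of the factor $\pi_0$, the singular part of $\gamma^{-1}$ attached to $\rho$ is $t^{-1}\prod(t^2+a_j^2)^{-1}$, and the Plancherel density contains $\prod a_j^2$. The product is $O(t^{-1})$. Otherwise the singular part is $\prod(t^2+a_j^2)^{-1}$, and the density contains $\prod_{i<j}(a_i-a_j)^2$. In that case
\[
\int_{[-1,1]^m}\frac{\prod_{i<j}(a_i-a_j)^2}{\prod_j(t^2+a_j^2)}\,da
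=m!\,\det\Bigl(\int_{-1}^1\frac{a^{i+j}\,da}{t^2+a^2}\Bigr)_{0\le i,j<m}=O(t^{-1}),
\]
because only the $(0,0)$ entry is unbounded.

A summand $\rho$ that does not occur in $\tau'$ gives no singularity. At least one is missing, since $\tau$ is multiplicity free and $\dim\tau'=\dim\tau$. So a neighbourhood of this point contributes $O(t)$. The remaining factors grow at most polynomially, by Stirling's formula at archimedean places. The rapid decrease of $k$ makes the estimates summable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
\emph{1. Regular tempered $\tau$.} By \eqref{eq:spectral} and Proposition~\ref{prop:rigid},
\[
\ell(M(s)f_{\Phi,s})=\frac{u_v^0(s)}{\gamma(s,\tau\times\chi)\,\gamma(2s,\tau,\wedge^2)}
\int\gamma(s+\tfrac12,\pi\times\tau)\,\epsilon(\pi,\tau)J_\pi(\Phi)\,d\mu(\pi)
\]
on the imaginary axis. The integral is holomorphic for $|\Re s|<\frac12$, so the identity extends to this strip. The function $\epsilon(\pi,\tau)J_\pi(\Phi)$ is continuous at regular $\pi$, including those where $\alpha=0$.

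Put $s=\frac12-t$, and use $\gamma(1-x)=\gamma(x)^{-1}$ and $\gamma(\frac12,\tau\times\chi)=\pm1$. By Lemma~\ref{lem:limit}, the right side divided by $u_v^0(s)$ tends to $\sum_{\pi\in\Pi_\tau}\pm J_\pi(\Phi)$. This is nonzero for suitable $\tau$ and $\Phi$, while the left side is holomorphic at $s=\frac12$. So no $u_v^0$ has a pole there. We obtain \eqref{eq:local} with $c_v=u_v^0(\frac12)$, and $\prod_{v\in S}|c_v|=1$.

\emph{2. Tempered $\tau$.} Approximate $\tau$ by regular parameters in the same family, along a sequence on which the signs are constant. Both sides are continuous, by Lemmas~\ref{lem:test} and~\ref{lem:ell} and (S3). The induced representations converge to direct sums which together contain each member of $\Pi_\tau$ once.

\emph{3. General $\tau$.} Write $\tau=\rho\oplus\tau_0\oplus\rho^\vee$ with $\tau_0$ tempered and $\rho$ having positive exponents. Multiply these exponents by $z\in\mathbb C$, to get families $\tau_z$ and $\pi_z=\Ind(\rho_z\otimes\pi_0)$ for $\pi_0\in\Pi_{\tau_0}$. The left side of \eqref{eq:local} is holomorphic on a neighbourhood of $|\Re z|\le1$.

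Fix a finite set of $K$-types, and take $\Phi$ of these types on both sides. For $z\in i\mathbb R$ we have
\[
J_{\pi_z}(\Phi)=\operatorname{tr}\bigl(A_{\pi_0}(z)\,\pi_z(\Phi^\vee)\bigr),\qquad\Phi^\vee(g)=\Phi(g^{-1}),
\]
where $A_{\pi_0}(z)$ is the finite matrix of $\alpha$ on these $K$-types. It is smooth in $z$, by (S3). At $z=1$ the $\pi_z$ are irreducible and inequivalent. By Burnside's theorem, the operators $\pi_1(\Phi^\vee)$ fill out the product of the matrix algebras. We can therefore solve the linear equations \eqref{eq:local} for the matrices. This shows that, at generic points of the axis, $A_{\pi_0}(z)$ agrees up to sign with a meromorphic function that is holomorphic at $z=1$.

A change of sign at a zero of finite order would contradict smoothness, so the sign is constant. Thus $A_{\pi_0}$ continues to $z=1$, and \eqref{eq:local} continues with it.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

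Let $\pi$, $\tau$ and $\phi$ be as in Theorem~\ref{thm:main}. Choose $S$ so that every place outside it is good and $\phi$ is spherical there. Propositions~\ref{prop:first} and~\ref{prop:second} compute the same number. Cancel $\mathcal C$ and apply Theorem~\ref{thm:local}. For $K$-finite $\Phi$ this gives
\begin{multline*}
\sum_{\pi'}\sum_{\phi'}B(\phi')\,\overline{B(\pi'(\bar\Phi)\phi')}\\
=2^{-r}\,\frac{\Delta^S\,L^S(\frac12,\tau\times\chi)}{L^S(1,\tau,\Sym^2)\,L^S(1,\eta)}
\prod_{v\in S}\Bigl(c_v\sum_{\sigma\in\Pi_{\tau_v}}\epsilon_\sigma J_\sigma(\Phi_v)\Bigr).
\end{multline*}

For $v\in S$, Burnside's theorem gives a $\Phi_v$ such that $\pi_v(\Phi_v^\vee)$ is the orthogonal projection onto $\mathbb C\phi_v$, and $\sigma(\Phi_v^\vee)=0$ for the other $\sigma\in\Pi_{\tau_v}$. By multiplicity one, the left side becomes $|B(\phi)|^2/\langle\phi,\phi\rangle$. The $v$-th sum on the right becomes $\pm\alpha_v(\phi_v,\phi_v)/\langle\phi_v,\phi_v\rangle_v$.

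Take absolute values and use $\prod_{v\in S}|c_v|=1$. The central value is nonnegative by Lapid's theorem \cite{Lap}. The values at $1$, and the local factors at $\frac12$ and $1$, are positive. Therefore
\[
\frac{|B(\phi)|^2}{\langle\phi,\phi\rangle}
=2^{-r}\,\frac{\Delta^S\,L^S(\frac12,\tau\times\chi)}{L^S(1,\tau,\Sym^2)\,L^S(1,\eta)}
\prod_{v\in S}\frac{|\alpha_v(\phi_v,\phi_v)|}{\langle\phi_v,\phi_v\rangle_v}.
\]
For $v\notin S$ we have $\alpha_v^\#(\phi_v)=\langle\phi_v,\phi_v\rangle_v$, by (S4) and analytic continuation. Completing the $L$-functions and restoring $C_T$ gives Theorem~\ref{thm:main}. \qed

\end{document}
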